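\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\tl}{\tilde}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
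\newcommand{\id}{\operatorname{id}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Jacobian rigidity]{Renormalization in the H\'enon family:\\
the average Jacobian is a complete invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Jacobian Rigidity Conjecture for strongly dissipative real analytic
H\'enon-like maps of period-doubling type: the Cantor attractors of two such
diffeomorphisms are $C^{1+\alpha}$-conjugate if and only if the average Jacobians are
equal. When they differ, we find the exact H\"older exponent of the conjugacy; the upper
bound of de Carvalho, Lyubich and Martens is sharp. We also show that the Hausdorff
dimension of the attractor is universal, and that the attractor of a diffeomorphism in
this class never has bounded geometry.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
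\tableofcontents

\section{Introduction}

The theory that grew out of the observations of Feigenbaum and of Coullet and Tresser
gives a complete picture of unimodal maps at the accumulation of period doubling. Their
renormalizations converge to a universal map, and any two of their Cantor attractors are
smoothly conjugate. The first property persists for strongly dissipative maps of the plane
\cite{CEK,GST}. De Carvalho, Lyubich and Martens \cite{CLM} discovered that the second does
not.

They considered infinitely renormalizable real analytic H\'enon-like maps
$$
F(x,y)=(f(x)-\eps(x,y),\,x),
$$
with $f$ unimodal and $\eps$ small. Such a map acts as the adding machine on a Cantor
attractor $\OO_F$, which has a marked point, the \emph{tip}, and a unique invariant
probability measure. The geometric mean of $|\det DF|$ with respect to this measure is the
\emph{average Jacobian} $b=b_F$. Let $h\colon\OO_F\to\OO_{\tl F}$ be the conjugacy that
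matches the tips, and let $\tl b=b_{\tl F}$. The Non-rigidity Theorem
\cite[Theorem 10.1]{CLM} says that for $b<\tl b$ the H\"older exponent of $h$ is at most
\begin{equation}\label{clm}
\frac12\Big(1+\frac{\log\tl b}{\log b}\Big).
\end{equation}

This left open whether $b$ is the only obstruction to rigidity. The question is Problem 3
in \cite[\S 13]{CLM} and Problem III(2) in \cite{LM1}. The affirmative answer was
formulated as the \emph{Jacobian Rigidity Conjecture} by Gaidashev, Johnson and Martens
\cite{GJM}, see also \cite{MPW}. It is known for $b=0$, and it is proved in \cite{GJM} for
area-preserving maps in the Eckmann--Koch--Wittwer universality class. For dissipative
diffeomorphisms, the strongest result we know of is the Probabilistic Rigidity Theorem of
Lyubich and Martens \cite{LM2}: whatever the Jacobians are, $h$ is smooth on subsets of
measure arbitrarily close to one.

\medskip
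In this paper we prove the conjecture for the class of \cite{CLM}. \emph{If $b=\tl b>0$,
then $h$ extends to a $C^{1+\alpha}$-diffeomorphism between neighborhoods of the
attractors, with a universal $\alpha>0$} (Theorem~\ref{rigidity}). If $b\ne\tl b$, then no
conjugacy is even bi-Lipschitz (Corollary~\ref{iff}).

We also show that \emph{(\ref{clm}) is the exact H\"older exponent}. More precisely,
$$
|h(z)-h(z')|\le C\,r^{\alpha_*}|\log r|^C,\qquad r=|z-z'|\le 1/2,
$$
where $\alpha_*$ is given by (\ref{clm}) if $b<\tl b$, and $\alpha_*=1$ otherwise
(Theorem~\ref{holder}). In particular $h$ is always H\"older. This answers Problem 4 of
\cite{CLM}, where the opposite answer was expected.

The same method settles Problems 5 and 6 of that list. \emph{The Hausdorff dimension of
$\OO_F$ equals that of the Feigenbaum attractor} (Theorem~\ref{dimension}); for the
dimension of the invariant measure, universality was proved in \cite{LM2}. Finally,
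\emph{$\OO_F$ has unbounded geometry for every $b>0$} (Theorem~\ref{unbounded}). This was
known for generic $b$ \cite{CLM} and, by the work of Hazard, Lyubich and Martens
\cite{HLM}, for almost every $b$.

\medskip
Our strategy for rigidity comes from \cite{GJM}. One removes the slowest stable direction
of renormalization by a change of variable, and checks that the remaining convergence is
faster than the distortion of the renormalization microscope. In the dissipative case this
cannot be done directly, because the branches of the microscope degenerate: on level $n$
their distortion can be super-exponentially large. The main observation of this paper is
that the degeneration factors out. A secant of the Cantor set is carried from level $n$ to
level $0$ by a matrix
$$
(-\si)^n\,Q_n\begin{pmatrix}1&0\\0&b^{j}\end{pmatrix},\qquad
\|Q_n\|=O(1),\quad \|Q_n^{-1}\|=O(\si^{-n}),
$$
where $\si=0.3995\ldots$ is the universal scaling factor and $j\in[0,2^n)$ labels the piece
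(\S\ref{secants}). For two maps with the same $b$ the diagonal factors cancel.

So we need convergence of renormalization, and of the normalized Jacobians, at a rate
$\rho<\si$. We prove that there are just two slower modes. Both have eigenvalue $-\si$ and
both come from changes of variable (\S\ref{spectrum}). Removing them gives a sharper form
of the Universality Theorem of \cite{CLM} (Theorem~\ref{universality}).

\begin{rem}
The spectral bound uses Lanford's computer-assisted enclosure of the Feigenbaum function
\cite{La}. Beyond that, it needs only the evaluation of explicit polynomials, which is
done in the Appendix. Our results do not cover maps that are not known to enter the
strongly dissipative class under renormalization, see \S\ref{problems}.
\end{rem}

\section{General notation and terminology}

We use the $l_\infty$-norm $|\cdot|$ on $\R^2$ and the associated operator norm. The
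coordinate projections are $\pi_1$ and $\pi_2$. Constants, including those implicit in
$O(\cdot)$ and $\asymp$, may depend on the maps under consideration, but not on levels or
points. We set $0^0=1$.

The group of dyadic integers is $\Z_2$, and $du$ is its Haar measure. For
$u=\sum u_k2^k\in\Z_2$ with digits $u_k\in\{0,1\}$, let
$$
j_k=\sum_{i<k}u_i2^i,\qquad u^{(k)}=2^{-k}(u-j_k).
$$

Let $g$ be the Feigenbaum function: $g$ is even, $g(0)=1$, $g(1)=-\si$, and
$$
g(g(\si x))=-\si g(x).
$$
Put $\la=\si^{-1}=2.5029\ldots$ and $I=[-\si,1]$. Define analytic diffeomorphisms
$\phi\colon I\to[g(\si),1]$ and $v\colon I\to[0,1]$ by $\phi(g(x))=g(\si x)$ and
$v(g(x))=x^2$. Then
\begin{equation}\label{ident}
g(\phi(t))=-\si t,\qquad v\circ\phi=\si^2v .
\end{equation}
The universal function of \cite{CLM} is $a(x)=v'(x)/v'(g(x))$. On $I$ we have (see the
Appendix)
\begin{equation}\label{crude}
2.09<|g'\circ\phi|\le\la,\qquad \si^2\le\phi'<0.2,\qquad 1.25<1/|v'|<1.53 .
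\end{equation}

The letter $U$ stands for a small complex metric neighborhood of $I$. Estimates for
functions of one or two variables refer to the sup-norm on $U$ or $U^2$. We shrink $U$
finitely many times without mention, so these estimates pass to derivatives.

\section{H\'enon renormalization}\label{renorm}

In this section we recall what we need from \cite{CLM}, in a convenient normalization.

Let $\II$ be the set of infinitely renormalizable maps of the class
$\II_\Omega(\bar\eps)$ of \cite[\S4]{CLM}, with $\bar\eps$ small, that are either
\emph{diffeomorphisms} ($\di_y\eps$ has no zeros) or \emph{degenerate} ($\eps\equiv0$, so
$b=0$).

\begin{defn}
A \emph{tower} is a sequence of real analytic maps $F_k(x,y)=(f_k(x,y),x)$, $k\ge k_0$,
together with \emph{branches}
$$
\psi^k_0(x,y)=(\phi_k(x,y),-\si y),\qquad \psi^k_1(x,y)=(-\si x,\phi_k(x,y)),
$$
such that
\begin{equation}\label{tower}
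F_k\circ\psi_0^k=\psi_1^k,\qquad F_k\circ\psi^k_1=\psi^k_0\circ F_{k+1}.
\end{equation}
We require that $f_k$ and $\phi_k$ be holomorphic on $U^2$ for large $k$, that
$f_k\to g(x)$ and $\phi_k\to\phi(x)$ exponentially fast, and that $\di_yf_k\to0$
super-exponentially fast.
\end{defn}

By \cite[\S3.5, Theorem 4.1, \S5.1]{CLM}, the renormalizations $R^kF$, $k\ge0$, of a map
$F\in\II$ form a tower, up to affine normalization. Indeed, after a fixed affine change
which turns the unimodal fixed point into $g$, the only difference is that $x\mapsto-\si x$
is replaced in \cite{CLM} by affine maps $s_k^{-1}$ converging to it exponentially fast.
The affine maps
$$
\ell_k(x)=\lim_{n\to\infty}s_k^{-1}\circ\dots\circ s_{n-1}^{-1}\big((-\la)^{n-k}x\big)
$$
tend to the identity exponentially fast and satisfy
$s_k^{-1}\circ\ell_{k+1}(x)=\ell_k(-\si x)$. We conjugate $R^kF$ by $\ell_k\times\ell_k$ and
call the result $F_k$. We identify $F$ with $F_0$.

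For large $k$ the branches are uniform contractions. So the relations
$$
z_k(2u+i)=\psi^k_i(z_{k+1}(u)),\qquad u\in\Z_2,\ i\in\{0,1\},
$$
define points $z_k(u)$, and $F_k(z_k(u))=z_k(u+1)$ by (\ref{tower}). The map $z=z_0$ is a
homeomorphism of $\Z_2$ onto $\OO_F$ \cite[Corollary 5.5]{CLM}. The tip is $z(0)$, and
$h=\tl z\circ z^{-1}$. The pieces $B^n_w$ of \cite{CLM} meet $\OO_F$ in the images of the
residue classes mod $2^n$. By \cite[Lemma 5.2]{CLM},
\begin{equation}\label{separ}
|\pi_i(z_n(u)-z_n(u'))|\asymp1,\quad i=1,2,\qquad\text{if $u-u'$ is odd.}
\end{equation}

Objects of the constant tower $F_*(x,y)=(g(x),x)$ are marked with a star. If
$f_k=g+O(\theta^k)$ with $\theta<1$, then $\phi_k=\phi+O(\theta^k)$, because
$f_k(\phi_k,-\si y)=-\si x$. As the branches contract, we then also have
\begin{equation}\label{points}
z_k(u)=z_*(u)+O(\theta^k).
\end{equation}

\section{The slow modes of renormalization}\label{spectrum}

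The convergence of a tower is governed by two operators,
\begin{align*}
\TT\de(x)&=-\la\big[\de(g(\si x))+g'(g(\si x))\,\de(-\si x)\big],\\
\LL J(x,y)&=J(\phi(x),-\si y)+J(-\si x,\phi(x)).
\end{align*}
The first is the derivative of $f\mapsto-\la f\circ f(-\si x)$ at $g$. The second
renormalizes the logarithm of the Jacobian. In this section we find their stable
eigenvalues of modulus at least $\si$.

Both operators are built from compositions with contractions. So they are compact on the
bounded holomorphic functions on $U$ and $U^2$ respectively, and their non-zero eigenvalues
do not depend on the small neighborhood $U$. Eigenvalues are counted with algebraic
multiplicity.

An even function can be written as $\de=w\circ g$. Then $\TT\de=(Tw)\circ g$, where
\begin{equation}\label{T}
Tw(t)=-\la\,w(-\si t)+\frac{w(\phi(t))}{\phi'(t)} .
\end{equation}
This form of the operator goes back to \cite{CCR,JMS}. Its spectrum has long been known
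numerically \cite{CCR}; for the effect of fast convergence on one-dimensional rigidity see
\cite{PR}. The following bound is proved in the Appendix.

\begin{lem}\label{two}
The operator $T$ has exactly two eigenvalues of modulus at least $\si$.
\end{lem}

\begin{prop}\label{specT}
The only eigenvalue of $\TT$ with $\si\le|\mu|<1$ is $-\si$. It is simple, with
eigenfunction $\xi(x)=g(x)^2-x^2g'(x)$.
\end{prop}

\begin{proof}
The map $f\mapsto-\la f\circ f(-\si x)$ sends the conjugate of $g$ by $x+sx^m$ to its
conjugate by $x+s(-\si)^{m-1}x^m$. Differentiating in $s$, we get $\TT\xi=-\si\xi$, and
$\TT e=e$ for $e=g-xg'$.

The derivative of the usual, normalized, doubling operator has an even eigenfunction
vanishing at $0$, with eigenvalue $4.669\ldots$ \cite{La}. This derivative differs from
$\TT$ by an operator with values in the line spanned by $e$, and $e(0)\neq0$. So
$4.669\ldots$ is an eigenvalue of $\TT$ on even functions. By Lemma~\ref{two}, $1$ and
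$4.669\ldots$ are the only eigenvalues of modulus at least $\si$ on even functions.

Generalized eigenfunctions with $\mu\ne0$ lie in the range of $\TT$, so they are analytic
on $[-1,1]$. On their odd parts $\TT$ acts by $\de\mapsto\la g'(g(\si x))\de(\si x)$. This
action is triangular on Taylor series at $0$. Since $g'(1)=-\la$, its diagonal entries are
$-\la,-\si,-\si^3,\dots$, and the assertion follows.
\end{proof}

\begin{prop}\label{specL}
On functions modulo constants, the only eigenvalue of $\LL$ with $|\mu|\ge\si$ is $-\si$.
It is simple, with eigenfunction $x-y$.
\end{prop}

\begin{proof}
Clearly $\LL(x-y)=-\si(x-y)$ and $\di_y\LL J=-\si(\di_yJ)\circ\psi_0^*$. Composition with
the contraction $\psi^*_0$ has the simple eigenvalue $1$, and its other eigenvalues are
smaller in modulus. So it remains to exclude eigenfunctions $J$ that depend only on $x$.
For such a function, $w=J'$ satisfies
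$$
\mu w(t)=-\si w(-\si t)+\phi'(t)\,w(\phi(t)).
$$
Let $M=\max_I|w'|$ and $r=\phi'(0)\in(0,\si)$. At $t=0$ we get
$(\mu+\si-r)w(0)=r\,(w(\phi(0))-w(0))$. Since $|\mu+\si-r|\ge r$, this gives $|w(0)|\le M$,
and so $|w|\le2M$ on $I$. By (\ref{phi2}), both $(\phi')^2$ and $|\phi''|$ are less than
$0.037$. Differentiating the equation, we obtain $\si M\le(\si^2+3\cdot0.037)M$. Hence
$M=0$ and $w=0$.
\end{proof}

We now fix a universal number $\rho\in(\si^2,\si)$ such that neither operator has
eigenvalues with $\rho\le|\mu|<\si$.

\section{Universality at a fast rate}\label{univ}

Here we remove the two slow modes. The result should be compared with
\cite[Theorem 7.9]{CLM}, where the rate is an unspecified number less than $1$.

\begin{lem}\label{linear}
Let $\KK$ be a compact operator with no eigenvalues of modulus $\theta\in(0,1)$, and let
$\|r_k\|\le\theta^k$ for $k\ge k_0$. Then the recursion $x_{k+1}=\KK x_k+r_k$ has a solution,
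linear in $(r_k)$, with $\|x_k\|\le C\theta^k$, where $C$ does not depend on $k_0$. Every
solution tending to $0$ has the form $\KK^kx+O(\theta^k)$, with $x$ in the spectral subspace
of the eigenvalues $\theta<|\mu|<1$.
\end{lem}

\begin{proof}
Let $P_-$ and $P_+$ be the spectral projections for $|\mu|<\theta$ and $|\mu|>\theta$. Take
$$
x_k=\sum_{k_0\le i<k}\KK^{k-1-i}P_-r_i-\sum_{i\ge k}\KK^{k-1-i}P_+r_i .
$$
Any other solution differs from this one by an orbit of $\KK$.
\end{proof}

\begin{lem}\label{change}
Let $(F_k)$ be a tower, and let $\eta_k=y+O(\si^k)$ be real holomorphic functions with
$\eta_k\circ\psi^k_0=-\si\eta_{k+1}$. Put $\Theta_k=(\eta_k\circ F_k,\eta_k)$. Then for
large $k$ the maps $\hat F_k=\Theta_k\circ F_k\circ\Theta_k^{-1}$ form a tower, with
branches $\Theta_k\circ\psi^k_i\circ\Theta_{k+1}^{-1}$.
\end{lem}

\begin{proof}
We have $\Theta_k=\id+O(\si^k)$, and the second coordinate of $\hat F_k$ is $x$. The
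relations (\ref{tower}) are preserved by conjugation. The second coordinate of
$\hat\psi^k_0$ is $-\si y$ by assumption. The first coordinate of $\hat\psi_1^k$ is
$-\si x$, since
$$
\eta_k\circ F_k\circ\psi_1^k=\eta_k\circ\psi_0^k\circ F_{k+1}=-\si\,\eta_{k+1}\circ F_{k+1}.
$$
The two remaining coordinates agree because $\hat F_k\circ\hat\psi_0^k=\hat\psi^k_1$.
Finally, $\di_y\hat f_k=-\det D\hat F_k$ is super-exponentially small.
\end{proof}

\begin{thm}[Universality]\label{universality}
Let $F\in\II$ be a diffeomorphism. After two changes of variable as in Lemma~\ref{change},
its tower satisfies
\begin{equation}\label{fast}
f_k(x,y)=g(x)+O(\rho^k),\qquad \det DF_k(x,y)=b^{2^k}a(x)\,(1+O(\rho^k)),
\end{equation}
with the universal rate $\rho<\si$.
\end{thm}

\begin{proof}
\emph{The unimodal part.} The first coordinate of the identity
$F_k^2\circ\psi_1^k=\psi_1^k\circ F_{k+1}$ reads
$$
-\si f_{k+1}(x,y)=f_k\big(f_k(-\si x,\phi_k(x,y)),\,-\si x\big).
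$$
So $\de_k=f_k(\cdot,0)-g$ satisfies $\de_{k+1}=\TT\de_k+O(\|\de_k\|^2)$, up to a
super-exponentially small term. By Lemma~\ref{linear} and Proposition~\ref{specT}, a bound
$\de_k=O(\theta^k)$ with $\si<\theta^2<1$ improves to $\de_k=O(\theta^{2k})$. Hence
$\de_k=O(\theta^k)$ for every $\theta>\si$, and $\de_{k+1}=\TT\de_k+O(\rho^k)$. One more
application of the lemma gives
$$
\de_k=c\,(-\si)^k\xi+O(\rho^k),\qquad c\in\R .
$$
Apply Lemma~\ref{change} with $\eta_k=y-c(-\si)^ky^2$. Conjugation by $x+sx^2$ turns $g$
into $g+s\xi+O(s^2)$, so the new tower satisfies the first estimate in (\ref{fast}). We
keep the notation $F_k$ for it.

\emph{The Jacobian.} The identity $F_k^2\circ\psi^k_0=\psi^k_0\circ F_{k+1}$ gives
$$
\det DF_{k+1}=\big((\det DF_k)\circ\psi^k_0\big)\,\big((\det DF_k)\circ\psi^k_1\big)\,
\frac{\di_x\phi_k}{(\di_x\phi_k)\circ F_{k+1}} .
$$
Long compositions of branches map $U^2$ into a small neighborhood of the Cantor set of
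$F_{k_0}$, on which $\det DF_{k_0}\ne0$. So for large $k$ the function $\det DF_k$ has no
zeros in $U^2$ and is positive at real points. Put $J_k=\log\det DF_k-\log a(x)$. By
(\ref{ident}),
$$
a(x)=a(\phi(x))\,a(-\si x)\,\frac{\phi'(x)}{\phi'(g(x))} .
$$
Therefore $J_{k+1}=\LL_kJ_k+O(\rho^k)$, where $\LL_kJ=J\circ\psi_0^k+J\circ\psi_1^k$. The
operators $\LL_k=\LL+O(\rho^k)$ preserve the line of constants, and modulo constants $\LL$
has spectral radius $\si<1$. So $J_k\to0$ and $J_{k+1}=\LL J_k+O(\rho^k)$ modulo constants.
By Lemma~\ref{linear} and Proposition~\ref{specL},
$$
J_k=\gamma_k+c'(-\si)^k(x-y)+O(\rho^k)
$$
with real constants $c'$ and $\gamma_k$. Evaluate this at $z_k(u)$ and integrate over
$\Z_2$. The average Jacobian of $F_k$ is $b^{2^k}$. The function $x-y$ is a coboundary for
$F_k$, so its integral vanishes. The function $\log a$ is a coboundary for $g$, so its
integral is $O(\rho^k)$ by (\ref{points}). Thus $\gamma_k=2^k\log b+O(\rho^k)$.

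\emph{The second change of variable.} Let $\KK_k\om=\la^2\om\circ\psi_0^k$ and
$\KK\om=\la^2\om\circ\psi^*_0$. Then $\KK_k=\KK+O(\rho^k)$ and $\KK v=v$. Choose
$\theta\in(\rho,\si)$ which is not the modulus of an eigenvalue of $\KK$. For large $k_0$,
Lemma~\ref{linear} and the contraction principle give a real solution $e_k=O(\theta^k)$,
$k\ge k_0$, of
$$
e_{k+1}=\KK e_k+(\KK_k-\KK)(v+e_k).
$$
The functions $v_k=v(x)+e_k$ satisfy $v_k\circ\psi^k_0=\si^2v_{k+1}$. Hence
Lemma~\ref{change} applies to
$$
\eta_k=y+s(-\si)^k(y^2-v_k),\qquad s\in\R .
$$
Since $v(g(x))=x^2$ and $\si\theta<\rho$, we have $\eta_k\circ F_k=x+O(\rho^k)$. Thus
$$
\Theta_k(x,y)=\big(x,\ y+s(-\si)^k(y^2-v(x))\big)+O(\rho^k),
$$
and the first estimate in (\ref{fast}) survives. Moreover,
$\log\det D\Theta_k=2s(-\si)^ky+O(\rho^k)$. So the conjugation adds
$2s(-\si)^k(x-y)+O(\rho^k)$ to $J_k$. Take $s=-c'/2$.
\end{proof}

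The changes of variable are $O(\si^k)$-close to the identity. So the original tower
satisfies (\ref{fast}) with $\si$ in place of $\rho$.

\section{Secants of the critical Cantor set}\label{secants}

In this section we follow a secant of the Cantor set through the microscope and split off
the part of its distortion that is due to $b$. We work with the tower of a map $F\in\II$.
Everything applies equally to a tower from Theorem~\ref{universality}, renumbered so that a
large level $k_0$ becomes level $0$ and $b^{2^{k_0}}$ becomes $b$.

Let $u\equiv u'\bmod 2^n$. For $k\le n$ put
$$
\De_k=(X_k,Y_k)=z_k(u^{(k)})-z_k(u'^{(k)}),\qquad t_k=\pi_1z_*(u^{(k)}).
$$
Note that $t_k=\phi(t_{k+1})$ if $u_k=0$, and $t_k=-\si t_{k+1}$ if $u_k=1$.

For $k<n$, let $A_k$ and $B_k$ be the mean values of $\di_xf_k$ and of
$-\di_yf_k=\det DF_k$ on the segment joining $z_k(2u^{(k+1)})$ to $z_k(2u'^{(k+1)})$. If
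$u=u'$, they are the values at this point. Along the segment, $f_k$ changes by
$-\si X_{k+1}$ and $y$ changes by $-\si Y_{k+1}$. So $x$ changes by
$-\si(X_{k+1}+B_kY_{k+1})/A_k$. In other words, $\De_k=-\si M_k\De_{k+1}$, where
$$
M_k=\begin{pmatrix}1/A_k&B_k/A_k\\0&1\end{pmatrix}\ \text{ if }u_k=0,\qquad
M_k=\begin{pmatrix}1&0\\1/A_k&B_k/A_k\end{pmatrix}\ \text{ if }u_k=1 .
$$
Write $B_k=a_kb^{2^k}$; in the degenerate case let $a_k=a(\phi(t_{k+1}))$. Then
$|A_k|\asymp|a_k|\asymp1$. For large $k$ this follows from convergence. On the finitely
many other levels it holds because $\di_xf_k$ has no zeros on the strip used to define the
renormalization \cite[\S3.5]{CLM}, and $F_k$ is a diffeomorphism if $b>0$.

For large $k$ we have $|A_k|>2$ and $|B_k|<1/2$, so that $\|M_k\|\le1$. Hence
$\De_k=O(\si^{n-k})$. Together with (\ref{points}) this gives, for some $\theta<1$,
\begin{equation}\label{Aa}
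A_k=g'(\phi(t_{k+1}))+O(\eps_k),\qquad a_k=a(\phi(t_{k+1}))+O(\eps_k),\qquad
\eps_k=\theta^k+\si^{n-k}.
\end{equation}

Now let $D_k=\diag(1,b^{j_k})$. Direct multiplication shows that $D_kM_k=N_kD_{k+1}$, where
\begin{equation}\label{N}
\begin{aligned}
N_k&=\begin{pmatrix}1/q_k&e_k\\0&1\end{pmatrix},& q_k&=A_k,&
e_k&=a_kb^{2^k-j_k}/A_k&&\text{if }u_k=0,\\
N_k&=\begin{pmatrix}1&0\\e_k&1/q_k\end{pmatrix},& q_k&=A_k/a_k,&
e_k&=b^{j_k}/A_k&&\text{if }u_k=1 .
\end{aligned}
\end{equation}
Put $Q_m=Q_m(u,u')=N_0N_1\cdots N_{m-1}$. Since $D_0$ is the identity,
\begin{equation}\label{factor}
\De_0=(-\si)^m\,Q_mD_m\De_m,\qquad 0\le m\le n .
\end{equation}

\begin{lem}\label{Q}
For $0\le l\le m\le n$ we have
$$
\|N_l\cdots N_{m-1}\|=O(1),\qquad|\det Q_m|\asymp\si^m,\qquad\|Q_m^{-1}\|=O(\la^m).
$$
\end{lem}

\begin{proof}
By (\ref{ident}), $g'(\phi(t))=-\la v'(\phi(t))/v'(t)$ and
$a(\phi(t))=v'(\phi(t))/v'(-\si t)$. So for \emph{both} values of the digit $u_k$,
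\begin{equation}\label{q}
q_k=-\la\,\frac{v'(t_k)}{v'(t_{k+1})}+O(\eps_k).
\end{equation}
The main terms telescope, $|q_k|\asymp1$, and $\sum\eps_k=O(1)$. This proves the estimate
for the determinant. By (\ref{crude}) the main terms exceed $2$ in modulus, so $|q_k|\ge1$
for all but a bounded number of $k$.

As $k$ runs through the positions with $u_k=1$, the integers $j_k\ge0$ strictly increase.
As $k$ runs through the positions with $u_k=0$, so do the integers $2^k-j_k\ge1$. Hence
$\sum|e_k|=O(\sum_ib^i)=O(1)$. Since $\|N_k\|\le1+|e_k|$ whenever $|q_k|\ge1$, the products
are bounded. The last estimate follows from the first two.
\end{proof}

\begin{cor}\label{expo}
If $u-u'$ is divisible by $2^n$ but not by $2^{n+1}$, then
$$
C^{-1}\si^{2n}\le|z(u)-z(u')|\le C\si^n .
$$
\end{cor}

\begin{proof}
By (\ref{separ}), $|D_n\De_n|\asymp1$. Apply (\ref{factor}) with $m=n$.
\end{proof}

\section{Rigidity of the critical Cantor set}

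We can now prove the main result.

\begin{thm}[Jacobian Rigidity]\label{rigidity}
There is a universal $\alpha>0$ with the following property. If $F,\tl F\in\II$ are
diffeomorphisms with the same average Jacobian, then $h\colon\OO_F\to\OO_{\tl F}$ extends to
a $C^{1+\alpha}$-diffeomorphism between neighborhoods of these sets in $\R^2$.
\end{thm}

\begin{proof}
On each piece of level $k_0$, the map $h$ is obtained from the conjugacy between the Cantor
sets of $F_{k_0}$ and $\tl F_{k_0}$ by composing with branches and their inverses. These are
analytic diffeomorphisms, and so are the changes of variable in
Theorem~\ref{universality}. So it is enough to treat two renumbered towers satisfying
(\ref{fast}) with the same $b$.

Let $u\equiv u'\bmod2^n$. By (\ref{fast}) and (\ref{points}), $\tl A_k-A_k$ and
$\tl a_k-a_k$ are $O(\rho^k)$. Hence $\tl N_k-N_k=O(\rho^k)$, while $\tl D_k=D_k$. Put
$H_m(u,u')=\tl Q_mQ_m^{-1}$. By Lemma~\ref{Q}, for $m<n$,
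\begin{equation}\label{cauchy}
H_{m+1}-H_m=\tl Q_m(\tl N_m-N_m)Q_{m+1}^{-1}=O((\la\rho)^m),
\end{equation}
and $\la\rho<1$. In particular, the limit $H(u)=\lim H_m(u,u)$ exists, and
$|\det H(u)|\asymp1$. We will show that it is the derivative of $h$ at $z(u)$.

Let $u-u'$ be divisible by $2^n$ but not by $2^{n+1}$. The segment defining $A_k$ and $a_k$
has length $O(\si^{n-k})$, so $N_k(u,u')-N_k(u,u)=O(\si^{n-k})$. By Lemma~\ref{Q},
$$
Q_m(u,u')-Q_m(u,u)=O(\si^{n-m}),\qquad
Q_m(u,u')^{-1}-Q_m(u,u)^{-1}=O(\si^{n-3m}),
$$
and likewise for $\tl Q_m$. Hence $H_m(u,u')-H_m(u,u)=O(\si^{n-3m})$. Take
$m=\lfloor n/4\rfloor$ and use (\ref{cauchy}) for both pairs. With
$\gamma=(\la\rho)^{1/4}>\si^{1/4}$ we obtain
\begin{equation}\label{Hn}
H_n(u,u')=H(u)+O(\gamma^n).
\end{equation}
The left-hand side is symmetric in $u$ and $u'$, so $H(u)-H(u')=O(\gamma^n)$.

By (\ref{separ}) and (\ref{points}), $\tl\De_n=E\De_n$ for a \emph{diagonal} matrix
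$E=\id+O(\rho^n)$. It commutes with $D_n$. So (\ref{factor}), Lemma~\ref{Q} and (\ref{Hn})
give
$$
\tl\De_0=(-\si)^n\tl Q_nED_n\De_n=\tl Q_nEQ_n^{-1}\De_0=\big(H(u)+O(\gamma^n)\big)\De_0 .
$$
Define $\alpha\in(0,1)$ by $\gamma=\si^{2\alpha}$. By Corollary~\ref{expo},
$\gamma^n=O(|\De_0|^\alpha)$. Thus, for $z=z(u)$ and $z'=z(u')$,
$$
|h(z)-h(z')-H(u)(z-z')|\le C|z-z'|^{1+\alpha},\qquad
\|H(u)-H(u')\|\le C|z-z'|^\alpha .
$$
These are the hypotheses of the Whitney Extension Theorem \cite[Ch.~VI]{St}. It gives a
$C^{1+\alpha}$-map of $\R^2$ that equals $h$ on the Cantor set and has derivative $H(u)$ at
$z(u)$. This map is injective on a compact set and has invertible derivative there. So it
is a diffeomorphism on a neighborhood of that set.
\end{proof}

\section{The H\"older exponent of the conjugacy}\label{holdersec}

We now compute all distances in $\OO_F$ up to logarithmic factors. As in \cite{LM2}, we cut
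the microscope of depth $n$ at a level of order $\log n$, beyond which the dynamics is
effectively one-dimensional.

Let $\varphi_0=\phi$ and $\varphi_1(t)=-\si t$. For a binary word $w=w_1\dots w_r$, possibly
empty, let $I_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_r}(I)$. Fix $b_0\in(0,1)$ larger than
the average Jacobians under consideration. Let $\kappa=\kappa(n)$ be the least integer with
$b_0^{2^\kappa}\le\si^{3n}$. Then $2^\kappa\asymp n$, and $\kappa<n$ for large $n$. Given
$u\in\Z_2$, write
$$
u_\kappa u_{\kappa+1}\dots u_{n-1}=0^m w,
$$
where the word $w$ is empty or begins with $1$. Put $j=j_\kappa$ and
\begin{equation}\label{d}
d_b(u,n)=|I_w|\,\si^m\max(\si^m,b^j).
\end{equation}

\begin{prop}\label{distance}
Let $F\in\II$, let $n$ be large, and let $u\equiv u'\bmod2^n$. Then
$|z(u)-z(u')|\le C\,d_b(u,n)$. If $u\not\equiv u'\bmod 2^{n+1}$, then also
$|z(u)-z(u')|\ge n^{-C}d_b(u,n)$.
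\end{prop}

\begin{proof}
Assume first that $u\not\equiv u'\bmod2^{n+1}$, so $|X_n|\asymp|Y_n|\asymp1$. Define
vectors $\De_k^0=(X^0_k,Y^0_k)$, $\kappa\le k\le n$, by the same recursion as $\De_k$,
starting from $\De_n$, but with all $B_k$ replaced by $0$. Since all the matrices involved
have norm at most $1$,
$$
|\De_\kappa-\De^0_\kappa|=O\Big(\sum_{k\ge\kappa}|B_k|\Big)=O(\si^{3n}).
$$
By (\ref{Aa}), $X^0_k=\varphi_{u_k}'(t_{k+1})(1+O(\eps_k))X^0_{k+1}$. So
$|X^0_{\kappa+m}|\asymp|I_w|$, by bounded distortion. Moreover,
$|Y^0_{\kappa+m}|\asymp|X^0_{\kappa+m}|$, because $w$ is empty or begins with $1$. The $m$
zeros multiply the first coordinate by a factor comparable to $\si^{2m}$, and the second by
$(-\si)^m$. By (\ref{crude}), $|I_w|\si^{2m}\ge\si^{2n}$, so the error above is negligible:
$$
|X_\kappa|\asymp|I_w|\si^{2m},\qquad|Y_\kappa|\asymp|I_w|\si^m .
$$
Thus $|D_\kappa\De_\kappa|\asymp d_b(u,n)$. By (\ref{factor}) and Lemma~\ref{Q},
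$|\De_0|/d_b(u,n)$ lies between $C^{-1}\si^{2\kappa}$ and $C\si^\kappa$, and
$\kappa=O(\log n)$. The upper bounds used only $\De_n=O(1)$, so they hold whenever
$u\equiv u'\bmod 2^n$.
\end{proof}

\begin{thm}\label{holder}
Let $F,\tl F\in\II$ have average Jacobians $b,\tl b\ge0$. Put
$$
\alpha_*=\frac12\Big(1+\frac{\log\tl b}{\log b}\Big)\ \text{ if }b<\tl b,\qquad
\alpha_*=1\ \text{ if }b\ge\tl b,
$$
so that $\alpha_*=1/2$ if $0=b<\tl b$. Then for $z,z'\in\OO_F$ with $0<r=|z-z'|\le1/2$,
$$
|h(z)-h(z')|\le C\,r^{\alpha_*}|\log r|^C .
$$
The map $h$ is not H\"older with any exponent larger than $\alpha_*$.
\end{thm}

\begin{proof}
By Corollary~\ref{expo}, the level $n$ on which $z$ and $z'$ separate is $O(|\log r|)$. So
by Proposition~\ref{distance} the estimate follows from $d_{\tl b}\le2\,d_b^{\alpha_*}$.
This is obvious if $b\ge\tl b$. If $b<\tl b$, let $\gamma=\log\tl b/\log b\in[0,1)$ and write
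$\max(\si^m,b^j)=\si^s$, where $0\le s\le m$. Then $\max(\si^m,\tl b^j)\le\si^{\gamma s}$,
and
$$
(m+\gamma s)-\alpha_*(m+s)=\tfrac12(1-\gamma)(m-s)\ge0 .
$$
Since $|I_w|<2$, the inequality follows.

Let us show that $\alpha_*$ is optimal. The points $z(0)$ and $z(2^n)$ have vertical
distance $\si^n|Y_n|$. So for every map in $\II$,
\begin{equation}\label{tip}
|z(0)-z(2^n)|\asymp\si^n ,
\end{equation}
and no exponent larger than $1$ is possible. If $b<\tl b$, optimality is
\cite[Theorem 10.1]{CLM}, and it can also be read off from (\ref{d}). Let $j$ be the least
positive integer with $b^j\le\si^n$. For large $n$ we have $j<2^\kappa$. Take $u=j$ and
$u'=j+2^n$. Then $m=n-\kappa$, so $d_b=\si^{2n+O(\log n)}$ and
$d_{\tl b}=\si^{(1+\gamma)n+O(\log n)}$.
\end{proof}

\begin{cor}\label{iff}
For diffeomorphisms $F,\tl F\in\II$ the following are equivalent:
\begin{enumerate}[\rm(1)]
\item $b_F=b_{\tl F}$;
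\item $F|\OO_F$ and $\tl F|\OO_{\tl F}$ are $C^{1+\alpha}$-conjugate;
\item $F|\OO_F$ and $\tl F|\OO_{\tl F}$ are bi-Lipschitz conjugate.
\end{enumerate}
\end{cor}

\begin{proof}
Only the implication from (3) to (1) remains. Any conjugacy has the form
$z(u)\mapsto\tl z(u+t)$ with $t\in\Z_2$. For large $k$ we have $\|\tl M_k\|\le1$, and
$\|\tl M_k\tl M_{k+1}\|\le3/4$ if the digits in positions $k$ and $k+1$ differ. If
$t\notin\Z$, its digits change infinitely often. Then
$|\tl z(t)-\tl z(t+2^n)|=o(\si^n)$, and by (\ref{tip}) the conjugacy is not bi-Lipschitz.
So $t\in\Z$. Composing with $\tl F^{-t}$, we see that $h$ is bi-Lipschitz.
Theorem~\ref{holder}, applied to $h$ and $h^{-1}$, gives $b=\tl b$.
\end{proof}

\section{Universality of the Hausdorff dimension}

Let $K=\bigcap_n\bigcup_{|w|=n}I_w$ be the Feigenbaum attractor. Its dimension is
approximately $0.538$.

\begin{thm}\label{dimension}
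For every $F\in\II$ we have $\HD(\OO_F)=\HD(K)$.
\end{thm}

\begin{proof}
The set $\OO_{F_*}=\{(g(y),y):y\in K\}$ is a bi-Lipschitz copy of $K$. By
Theorem~\ref{holder}, the conjugacy $\OO_F\to\OO_{F_*}$ is H\"older with every exponent less
than $1$. So $\HD(K)\le\HD(\OO_F)$.

Let $s>\HD(K)$. By Bowen's formula \cite[Ch.~5]{Fa}, the sums $Z_r=\sum_{|w|=r}|I_w|^s$
decay exponentially. By Proposition~\ref{distance}, the $s$-th powers of the diameters of
the $2^n$ sets $z(u+2^n\Z_2)$ add up to at most
$$
C\,2^\kappa\sum_{m=0}^{n-\kappa}\si^{ms}Z_{n-\kappa-m}.
$$
This tends to $0$, since $2^\kappa\asymp n$. Hence $\HD(\OO_F)\le s$.
\end{proof}

\section{Unbounded geometry}

The Cantor set has \emph{bounded geometry} if, for every piece, the diameters of its two
subpieces are comparable to the distance between them \cite[\S11]{CLM}. One may use either
the pieces or their intersections with $\OO_F$. For an integer $0\le J<2^n$, let
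$$
r_n(J)=|z(J)-z(J+2^n)| .
$$
The points $z(J)$ and $z(J+2^{n+1})$ lie in one piece of level $n+1$, and $z(J+2^n)$ lies in
the other subpiece of the same piece of level $n$. So with either definition, bounded
geometry implies that the ratios $r_n(J)/r_{n+1}(J)$ are bounded away from zero.

\begin{thm}\label{unbounded}
For every diffeomorphism $F\in\II$ we have $\inf_{n,J}r_n(J)/r_{n+1}(J)=0$. In particular,
$\OO_F$ does not have bounded geometry.
\end{thm}

The mechanism is the overlapping of projections used in \cite{CLM,HLM}. There it is
produced by a resonance between $b^{2^k}$ and a power of $\si$, which is a condition on $b$.
We use $b^{2^kj}$ for all odd $j$, and then no condition is left.

Let $j$ be an odd positive integer with binary digits $w_0=1,w_1,\dots,w_{L-1}$. Put
$\tau_i=\pi_1z_*(\lfloor j/2^i\rfloor)$ and $q^*_i=-\la v'(\tau_i)/v'(\tau_{i+1})$. For
$\nu=0,1$ let $\Pi_\nu$ be the product of the $q_i^*$ over all $i<L$ with $w_i=\nu$. Define
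$$
\zeta(j)=-g'(\phi(\tau_1))\,\Pi_0/\Pi_1 .
$$
Let $\T$ be the quotient of the multiplicative group $\R\smallsetminus\{0\}$ by the powers
of $-\si$. It is a circle.

\begin{lem}\label{dense}
For every $\beta\in\T$, the set $\{\beta^j\zeta(j): j\text{ odd}\}$ is dense in $\T$.
\end{lem}

\begin{proof}
Let $\chi(t)=(v'(t)/v'(-\si t))^2$ and $\Phi(t)=-g'(\phi(t))v'(-\si t)/v'(1)$. The product
$\Pi_0\Pi_1$ telescopes, so in $\T$ we have
$$
\beta^j\zeta(j)=\Phi(\tau_1)\prod_{i:\,w_i=1}\beta^{2^i}\chi(\tau_{i+1}).
$$
Let $w_i=1$. If $w_i$ is followed by many zeros, or is the last digit, then $\tau_{i+1}$ is
close to $1$. If the next $1$ is in position $i+l$, and it is followed by many zeros or is
the last digit, then $\tau_{i+1}$ is close to $s_l=\phi^{l-1}(-\si)$.

Choose an infinite set $S$ of positions $i$ along which $\beta^{2^i}$ converges to some
$\hat\beta\in\T$. Build $j$ from the initial digit $1$ and finitely many widely separated
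blocks. Each block is either a single $1$ in position $i+l$, $l\ge0$, or a pair of ones in
positions $i$ and $i+l$, $l\ge1$, where $i\in S$. As the separations tend to infinity, the
factors contributed by these blocks tend respectively to
$$
\gamma_l=\hat\beta^{2^l}\chi(1)\qquad\text{and}\qquad\gamma_0\gamma_l\,\chi(s_l)/\chi(1).
$$
So the closure of our set contains a translate of the closed semigroup $\Gamma$ generated by
these elements. A closed subsemigroup of a compact group is a subgroup. Hence $\Gamma$
contains all $\chi(s_l)/\chi(1)$. The positive analytic function $\chi$ is not constant,
since $\chi(0)=1\ne\chi(1)$ (see the Appendix). As $s_l\to1$ and $s_l\ne1$, these elements
tend to $1$ and differ from $1$ for large $l$. So $\Gamma$ is not discrete, and
$\Gamma=\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unbounded}]
Fix $j$ as above. Let $J=2^kj$ and $n=k+L+m$, and apply \S\ref{secants} to $u=J$,
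$u'=J+2^n$. We let $k,m\to\infty$. For $i>k$, both $j_i$ and $2^i-j_i$ are at least $2^k$.
So $\sum_{i>k}|e_i|\to0$.

Consider first the final $m$ zeros. For $1\le r\le m$, the number $A_{n-r}$ is within
$O(\theta^{n-r})$ of the mean of $g'$ on $[\phi^r(-\si),1]$, which equals
$$
-\si\,\frac{1-\phi^{r-1}(-\si)}{1-\phi^r(-\si)} .
$$
These means telescope, and $\la^{2m}(1-\phi^m(-\si))$ has a non-zero limit. Also
$\De_n\to(1+\si,-1)$. Therefore
$$
N_{k+L}\cdots N_{n-1}D_n\De_n=b^JY_n\,(\zeta_n+o(1),\,1),\qquad
\zeta_n=c_0(-\si)^mb^{-J}(1+o(1)),
$$
where $c_0\ne0$ is universal. Suppose that $\zeta_n\to\zeta\in\R\smallsetminus\{0\}$.

The matrices $N_{k+1},\dots,N_{k+L-1}$ converge to diagonal ones, with $q_{k+i}\to q_i^*$ by
(\ref{q}). Since $j_k=0$, we have $e_k\to1/g'(\phi(\tau_1))$. So
$$
\frac{N_k\cdots N_{n-1}D_n\De_n}{b^JY_n}\longrightarrow
\Big(\frac{\zeta}{\Pi_0},\ \frac{1-\zeta/\zeta(j)}{\Pi_1}\Big).
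$$
The first $k$ digits of $J$ vanish. So $Q_k$ is upper triangular, with diagonal entries
$O(\si^k)$ and $1$, and its norm is bounded independently of $j$. Replacing $n$ by $n+1$
replaces $\zeta$ by $-\si\zeta$. Hence (\ref{factor}) gives
\begin{equation}\label{ratio}
\limsup\frac{r_n(J)}{r_{n+1}(J)}\le C\,\frac{|1-\zeta/\zeta(j)|}{|1+\si\zeta/\zeta(j)|},
\end{equation}
with $C$ independent of $j$ and $\zeta$.

Now let $k$ run through a sequence along which $b^{2^k}$ converges to some $\beta\in\T$. For
any real $\zeta$ in the class $c_0\beta^{-j}$, there are $m=m(k)\to\infty$ such that
$\zeta_n\to\zeta$. By Lemma~\ref{dense}, we can choose $j$ and such a $\zeta$ with
$\zeta/\zeta(j)$ as close to $1$ as we wish. The theorem follows from (\ref{ratio}).
\end{proof}

\begin{rem}
By Proposition~\ref{distance}, the ratios $r_n(J)/r_{n+1}(J)$ decay at most like a power of
$n$. The proof of Theorem 11.1 in the arXiv version of \cite{CLM} asserts a much smaller
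relative gap, of order $b^{2^k}\si^k$. The factor $b^{2^k}$ should be dropped: in the
notation of that proof, the vertical size of $F_k^2(Q)$ is the horizontal size of $F_k(Q)$,
which has order $\si^{n-k}b^{2^{k+1}}$. The theorem itself is not affected.
\end{rem}

\section{Open Problems}\label{problems}

\begin{enumerate}
\item Theorem~\ref{rigidity} applies to analytic diffeomorphisms whose return map of some
period $2^k$ is analytically conjugate to a map in $\II$. Is this the case for every
dissipative H\'enon map at the accumulation of period doubling? This is a form of Problem 1
of \cite{CLM}; see \cite{Y} for progress.
\item What is the best $\alpha$ in Theorem~\ref{rigidity}? We have not tried to optimize it.
\item Non-rigidity holds for all stationary combinatorics \cite{H}. For which of them do the
spectral bounds of \S\ref{spectrum} hold, and is the average Jacobian a complete invariant
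when they fail?
\end{enumerate}

\section{Appendix: The spectral bound}

\subsection{Bounds on the Feigenbaum function}
We use the following result of Lanford \cite{La}. It is restated with the coefficients, and
with a smaller error, in \cite[\S2]{HS}; much tighter enclosures are proved in \cite{BOT}.
\emph{One has}
$$
g(x)=1-x^2\Big(\frac{\nu_0}{10}+\sum_{i\ge1}\nu_i\Big(\frac{x^2-1}{2.5}\Big)^i\Big),
$$
\emph{where $(\nu_i)$ is within $10^{-4}$, in the $l_1$-norm, of the sequence}
\begin{gather*}
13.995353,\ -0.370203,\ -0.105164,\ 0.046892,\ -0.006572,\\
-0.000924,\ 0.000602,\ -0.000073,\ -0.000039,\ 0.000001,\ 0,\ 0,\dots
\end{gather*}
Termwise differentiation shows that on $[0.75,1]$ the corresponding polynomial gives
$g,g',\dots,g^{(5)}$ with errors at most $10^{-4}$ times $0.1$, $0.8$, $4$, $12$, $50$, $300$
respectively. All the numbers below are obtained from this polynomial.

Let $x_0=\phi(0)$, the positive zero of $g$, and $x_1=\phi(-\si)=g(\si)$. Within
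$2\cdot10^{-5}$ we have $\si=0.39954$ and $x_0=0.83237$. Within two units of the last digit,
$$
\begin{array}{l|cccc}
 &g'&g''&g'''&g^{(4)}\\ \hline
x_1=0.7589&-2.099&-2.102&3.023&6.19\\
x_0=0.8324&-2.245&-1.863&3.490&6.53\\
1&-2.503&-1.184&4.621&6.85
\end{array}
$$
On $[x_1,1]$ we have $6<g^{(4)}<7$ and $g^{(5)}>-1$. In particular, $g'$, $g''$ and $g'''$
are monotone there. The functional equation gives $g'(1)=-\la$. The function
$1/|v'(g(x))|=|g'(x)|/2x$ decreases from $1.527\ldots$ to $1.251\ldots$ on $[0,1]$. This
proves (\ref{crude}), and shows that $v'(1)\neq v'(-\si)$.

Let $p=1/\phi'=-\la g'\circ\phi$. Then $p'=(g''/g')\circ\phi$ and
$pp''=(g''/g')'\circ\phi$. Consequently $p$ is increasing and $0<p'<1.01$. Moreover,
\begin{equation}\label{phi2}
p(-\si)^2>27.5,\qquad p(0)^2>31.5,\qquad(\phi')^2<0.037,\qquad|\phi''|=p'/p^2<0.037 .
\end{equation}
Within $5\cdot10^{-4}$,
$$
p_0:=p(0)=5.6188,\qquad p_1:=p'(0)=0.8298,\qquad p_2:=p''(0)=-0.3992 .
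$$

Let $S$ be the Schwarzian derivative of $g$. Put $c_1=g''/g'$ and $c_i=-g^{(i+1)}/g'$ for
$i=2,3,4$. Then
\begin{gather*}
S=-c_2-\tfrac32c_1^2,\qquad S'=-c_3+4c_1c_2+3c_1^3,\\
S''=-c_4+5c_1c_3-4c_2^2-17c_1^2c_2-9c_1^4 .
\end{gather*}
On $[x_1,1]$ we have $c_1>0$, $c_2>1.2$, $c_3<3.35$ and $c_4>-0.48$. Hence
$$
S''<-5.28+16.75\,c_1-20.4\,c_1^2<0 .
$$
Since $S<0$ and $S'(1)>1$, both $|S|$ and $|S'|$ decrease on $[x_1,1]$. Evaluating them at
$x_1$ and $x_0$, we get
\begin{equation}\label{S}
|S|<2.95,\ \ |S'|<5.85\ \text{ on }[x_1,x_0];\qquad
|S|<2.6,\ \ |S'|<4\ \text{ on }[x_0,1].
\end{equation}

\subsection{Proof of Lemma~\ref{two}}
Let $\Pi$ be the projection onto the Taylor polynomial of degree two at $0$. Consider the
compact operators
$$
T_\tau=\Pi T+\tau(\id-\Pi)T,\qquad0\le\tau\le1 .
$$
We will show that none of them has an eigenvalue of modulus $\si$, and that $T_0$ has two
eigenvalues of larger modulus. The rank of the spectral projection for $|\mu|>\si$ is then
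independent of $\tau$, and the lemma follows.

Suppose that $T_\tau w=\mu w$ with $|\mu|=\si$. Let $M=\max_I|w'''|$ and
$w_i=w^{(i)}(x_0)$.

\emph{The two-jet.} The equation $\Pi Tw=\mu\Pi w$ says that
\begin{align*}
(\mu+\la)\,w(0)&=p_0w_0,\\
(\mu-1)\,w'(0)&=p_1w_0+w_1,\\
(\mu+\si)\,w''(0)&=p_2w_0+(p_1w_1+w_2)/p_0 .
\end{align*}
By Taylor's formula at $x_0$, this is the system
$$
\begin{pmatrix}
\mu+\la-p_0&-x_0(\mu+\la)&\frac12x_0^2(\mu+\la)\\
-p_1&\mu-2&-x_0(\mu-1)\\
-p_2&-p_1/p_0&\mu+\si-1/p_0
\end{pmatrix}
\begin{pmatrix}w_0\\w_1\\w_2\end{pmatrix}
=\int_0^{x_0}\begin{pmatrix}\frac12(\mu+\la)s^2\\(1-\mu)s\\\mu+\si\end{pmatrix}w'''(s)\,ds .
$$
Its determinant is the characteristic polynomial of $\Pi T$ on quadratic polynomials,
$$
P(\mu)=\mu^3-5.570\mu^2+4.111\mu+0.721 .
$$
By Cramer's rule,
$$
P(\mu)\,w_i=\sum_{r=0}^3\mu^r\int_0^{x_0}P_{ir}(s)\,w'''(s)\,ds,
$$
where the $P_{ir}$ are quadratic polynomials. Their coefficients, and the integrals of their
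absolute values, are as follows:
$$
\begin{array}{cc|rrr|c}
i&r&s^2\ \ &s\ \ &1\ \ &\int_0^{x_0}|P_{ir}|\\ \hline
0&0&-0.401&0.334&0&0.039\\
0&1&-2.540&1.883&0.346&0.452\\
0&2&0.301&-1.384&1.005&0.415\\
0&3&0.500&-0.832&0.346&0.096\\ \hline
1&0&0.646&-1.037&0.749&0.388\\
1&1&0.881&-1.996&0.390&0.279\\
1&2&0.249&4.033&-3.381&1.374\\
1&3&0&-1&0.832&0.346\\ \hline
2&0&1.153&-1.292&1.799&1.272\\
2&1&-0.039&1.107&2.183&2.193\\
2&2&-0.200&0.185&-5.407&4.475\\
2&3&0&0&1&0.832
\end{array}
$$
With the above accuracy of the data, the coefficients of $P$ and $P_{ir}$ are correct within
$0.004$, and the integrals within $0.006$. So the sums $\sum_r\si^r\int|P_{ir}|$ are less
than $0.305$, $0.76$ and $2.93$ for $i=0,1,2$.

We have $P(-\si)<-1.86$, $P(\si)>1.53$ and $P(2)<0$. So $P$ has three real roots, one in
$(-\si,\si)$ and two in $(\si,\infty)$. This is the claim about $T_0$. On the circle
$|\mu|=\si$, the function $|P(\mu)|^2$ is a product of three positive affine functions of
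$\operatorname{Re}\mu$. Its logarithm is concave, so it attains its minimum at $\si$ or
$-\si$. Thus $|P(\mu)|>1.53$, and
\begin{equation}\label{jet}
|w_0|\le0.2M,\qquad|w_1|\le0.5M,\qquad|w_2|\le2M .
\end{equation}

\emph{The third derivative.} Differentiating (\ref{T}) three times gives
$$
(Tw)'''(t)=\si^2w'''(-\si t)+\frac{(w'''+2Sw'+S'w)(\phi(t))}{p(t)^2}.
$$
If $t\in[-\si,0]$, then $\phi(t)\in[x_1,x_0]$, an interval of length less than $0.074$. By
(\ref{jet}) and Taylor's formula, $|w'|\le0.651M$ and $|w|\le0.243M$ there. By (\ref{phi2})
and (\ref{S}), the modulus of the second term is at most
$$
\frac{1+2\cdot2.95\cdot0.651+5.85\cdot0.243}{27.5}\,M\le0.23M .
$$
If $t\in[0,1]$, then $\phi(t)\in[x_0,1]$, an interval of length less than $0.168$. There
$|w'|\le0.851M$ and $|w|\le0.314M$, and the modulus of the second term is at most
$$
\frac{1+2\cdot2.6\cdot0.851+4\cdot0.314}{31.5}\,M\le0.23M .
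$$
Since $\mu w'''=\tau(Tw)'''$, we obtain $\si M\le(\si^2+0.23)M\le0.39M$. As $\si>0.399$, this
forces $M=0$. Then $w=0$ by (\ref{jet}). \qed

\section{List of special notations}

\begin{itemize}
\item[] $a$, $v$, $\phi$ universal one-dimensional functions, \S2
\item[] $A_k$, $B_k$, $a_k$ mean derivatives along a secant, \S\ref{secants}
\item[] $D_k$, $M_k$, $N_k$, $Q_k$ secant matrices, \S\ref{secants}
\item[] $g$ Feigenbaum function; $\si=\la^{-1}$ scaling factor, \S2
\item[] $\II$ class of infinitely renormalizable maps, \S\ref{renorm}
\item[] $j_k$, $u_k$, $u^{(k)}$ residue, digit and shift of $u\in\Z_2$, \S2
\item[] $\LL$, $\TT$, $T$ linearized operators; $\rho$ fast rate, \S\ref{spectrum}
\item[] $\psi^k_i$ branches; $z_k(u)$ point of the Cantor set of $F_k$, \S\ref{renorm}
\end{itemize}

\begin{thebibliography}{MPW}

\bibitem[BOT]{BOT} A. Burbanks, A. Osbaldestin, J. Thurlby, \emph{Rigorous
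computer-assisted bounds on renormalisation fixed point functions, eigenfunctions, and
universal constants}, arXiv:2103.05991.

\bibitem[CCR]{CCR} F. Christiansen, P. Cvitanovi\'c, H. H. Rugh, \emph{The spectrum of the
period-doubling operator in terms of cycles}, J. Phys. A 23 (1990), L713--L717.

\bibitem[CEK]{CEK} P. Collet, J.-P. Eckmann, H. Koch, \emph{Period doubling bifurcations for
families of maps on $\R^n$}, J. Stat. Phys. 25 (1981), 1--14.

\bibitem[CLM]{CLM} A. de Carvalho, M. Lyubich, M. Martens, \emph{Renormalization in the
H\'enon family, I: universality but non-rigidity}, J. Stat. Phys. 121 (2005), 611--669.
Statements are numbered as in arXiv:math/0508477.

\bibitem[Fa]{Fa} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem[GJM]{GJM} D. Gaidashev, T. Johnson, M. Martens, \emph{Rigidity for infinitely
renormalizable area-preserving maps}, Duke Math. J. 165 (2016), 129--159.

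\bibitem[GST]{GST} J.-M. Gambaudo, S. van Strien, C. Tresser, \emph{H\'enon-like maps with
strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither
sinks nor sources}, Nonlinearity 2 (1989), 287--304.

\bibitem[H]{H} P. Hazard, \emph{H\'enon-like maps with arbitrary stationary combinatorics},
arXiv:1002.4186.

\bibitem[HLM]{HLM} P. Hazard, M. Lyubich, M. Martens, \emph{Renormalisable H\'enon-like maps
and unbounded geometry}, arXiv:1002.3942.

\bibitem[HS]{HS} P. Hertling, C. Spandl, \emph{Computing a solution of Feigenbaum's
functional equation in polynomial time}, Log. Methods Comput. Sci. 10 (4:7) (2014), 1--9.

\bibitem[JMS]{JMS} Y. Jiang, T. Morita, D. Sullivan, \emph{Expanding direction of the period
doubling operator}, Comm. Math. Phys. 144 (1992), 509--520.

\bibitem[La]{La} O. E. Lanford III, \emph{A computer-assisted proof of the Feigenbaum
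conjectures}, Bull. Amer. Math. Soc. 6 (1982), 427--434.

\bibitem[LM1]{LM1} M. Lyubich, M. Martens, \emph{Renormalization in the H\'enon family, II:
the heteroclinic web}, arXiv:0804.0780.

\bibitem[LM2]{LM2} M. Lyubich, M. Martens, \emph{Probabilistic universality in
two-dimensional dynamics}, arXiv:1106.5067.

\bibitem[MPW]{MPW} M. Martens, L. Palmisano, B. Winckler, \emph{The rigidity conjecture},
arXiv:1612.08939.

\bibitem[PR]{PR} A. Pinto, D. Rand, \emph{Global phase space universality, smooth
conjugacies and renormalisation, II}, Nonlinearity 5 (1992), 49--79.

\bibitem[St]{St} E. Stein, \emph{Singular Integrals and Differentiability Properties of
Functions}, Princeton University Press, 1970.

\bibitem[Y]{Y} J. Yang, \emph{On regular H\'enon-like renormalization}, arXiv:2411.08317.

\end{thebibliography}

\end{document}
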